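\documentclass[11pt]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pic}{Pic}
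\DeclareMathOperator{\Ha}{Ha}
\DeclareMathOperator{\Prob}{Prob}
\numberwithin{equation}{section}

\begin{document}

\title[The Sato--Tate law in short intervals]{The Sato--Tate law in short intervals for one-parameter families of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an elliptic curve over $\Q(T)$ with non-constant $j$-invariant, and reduce it modulo a large prime $p$. We show that the Frobenius traces of the fibres follow the Sato--Tate law in every interval of measure at least $p^{-1/2+\eps}$. This range is optimal up to $\eps$, and the one previously known was $p^{-1/4+\eps}$. The same holds over the extensions of a fixed finite field, for families that are unramified above the supersingular curves. We also exhibit, in every odd characteristic, a family in which a reciprocity law excludes many traces that pass all congruence tests.
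\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal E\to U$ be a family of elliptic curves with non-constant $j$-invariant, where $U$ is a smooth and geometrically connected curve over a finite field $\F_q$ of characteristic $p$. For a power $Q$ of $q$ and an elliptic curve $E$ over $\F_Q$ we write $a(E)=Q+1-\#E(\F_Q)$. The Sato--Tate measure of an interval $J\subseteq[-2\sqrt Q,2\sqrt Q]$ is
\[
\mu(J):=\frac{1}{2\pi Q}\int_J\sqrt{4Q-x^2}\,dx\,.
\]

By a theorem of Deligne \cite[3.5]{Del}, the proportion of $u\in U(\F_Q)$ with $a(\mathcal E_u)\in J$ is close to $\mu(J)$. For the reduction modulo $p$ of a family over $\Q(T)$, the estimates of Michel \cite{Mic} give an error term $O(p^{-1/4})$, see Miller and Murty \cite{MM} and, for a recent account, \cite{HW}. This gives no asymptotic formula once $\mu(J)\leqslant p^{-1/4}$. Since the traces are integers, the natural limit is $p^{-1/2}$. David, Koukoulopoulos and Smith \cite{DKS} reached this limit, up to $p^\eps$, for the family of \emph{all} elliptic curves (see also \cite{BZ,Ma}). Their starting point is Deuring's class number formula, which has no analogue for a general family. Our purpose is to reach the same limit for arbitrary one-parameter families.

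We call $j_0\in\Fb_p$ \emph{regular} if all points of the smooth completion of $U$ where $j=j_0$ lie in $U$, and the map from $U$ to the moduli stack of elliptic curves is \'etale at these points. For $j_0\neq0,1728$ the last condition says that $j$ is unramified above $j_0$. We work in one of two settings:
\begin{itemize}
\item[(I)] We fix polynomials $f,g\in\Z[T]$ such that $y^2=x^3+f(T)x+g(T)$ is an elliptic curve over $\Q(T)$ with non-constant $j$-invariant. The family consists of its smooth fibres modulo $p$, and $Q=p$ tends to infinity.
\item[(II)] We fix a family over $\F_q$ for which all supersingular $j$-invariants are regular, and $Q=q^n$ tends to infinity.
\end{itemize}
Implied constants may depend on the fixed family and on $\eps$.

\begin{thm}\label{thm:ST}
Fix $\eps>0$. In both settings we have
\[
\#\{u\in U(\F_Q):\ a(\mathcal E_u)\in J\}=(1+o(1))\cdot Q\,\mu(J)\,,
\]
uniformly for the intervals $J$ such that $\mu(J)\geqslant Q^{-1/2+\eps}$.
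\end{thm}

The proof treats the traces one at a time. An \emph{ordinary trace} is an integer $A$ coprime to $p$ with $A^2<4Q$, and for such $A$ we set
\[
\cN(A):=\#\{u\in U(\F_Q):\ a(\mathcal E_u)=A\}\,,\qquad h(A):=\sum_{a(E)=A}\frac1{\#\Aut E}\,.
\]
Here and below, sums over $E$ run through isomorphism classes over $\F_Q$. Write $\widehat\Z'=\prod_{\ell\neq p}\Z_\ell$, let $\Gamma\subseteq\GL_2(\widehat\Z')$ be the image of $\pi_1(U)$ acting on the Tate module, and define
\[
\nu(A):=\lim_{m}\ \frac{\Prob\big(\tr g\equiv A \bmod m\ \big|\ g\in\Gamma,\ \det g=Q\big)}{\Prob\big(\tr g\equiv A\bmod m\ \big|\ g\in\GL_2(\widehat\Z'),\ \det g=Q\big)}\,,
\]
where $m$ runs through the integers coprime to $p$, ordered by divisibility. The model of Lang and Trotter, in the form given by Gekeler \cite{Gek}, predicts that $\cN(A)$ is about $\nu(A)h(A)$. Katz \cite{Katz} formulated the function field version of the Lang--Trotter conjecture, proved it for certain modular families, and left the general case open. The sum of all $h(A)$ is about $Q$, so the exceptional set in the next result is very thin.

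\begin{thm}\label{thm:pointwise}
Fix $\eps>0$. In both settings there are a constant $c>0$ and, for each $Q$, a set $X$ of ordinary traces with $\sum_{A\in X}h(A)\ll Q^{1/2+\eps}$ such that every ordinary trace $A\notin X$ satisfies
\[
\cN(A)=\Big(\nu(A)+O\big(e^{-c\log Q/\log\log Q}\big)\Big)\cdot h(A)\,.
\]
\end{thm}

\begin{cor}\label{cor:localglobal}
Fix $\eps>0$, and consider the ordinary traces $A$ with $|A|\leqslant\sqrt Q$ such that $\Gamma$ has an element of trace $A$ and determinant $Q$. In both settings, all but $O(Q^\eps)$ of them satisfy $\cN(A)=Q^{1/2+o(1)}$.
\end{cor}

This local-global principle becomes false if we drop the hypothesis in (II). We denote by $\Ha(E,\omega)$ and $\Delta(E,\omega)$ the Hasse invariant and the discriminant of an elliptic curve with a non-zero invariant differential.

\begin{thm}\label{thm:obstruction}
Let $p$ be odd, and let $U$ be the curve over $\F_p$ classifying the triples $(E,\omega,t)$ with $\Ha(E,\omega)=1$ and $\Delta(E,\omega)=t^8$. Let $R$ be an even power of $p$ and set $Q=R^2$. Suppose that $0<m<2\sqrt R$, that $m\equiv1\pmod p$, and that all prime factors of $m$ are congruent to $1$ modulo $4$. Then the ordinary trace $A=m^2-2R$ satisfies
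\[
\cN(A)=0\,.
\]
There is however no congruence obstruction: the image of $\pi_1(U)$ in $\GL_2(\widehat\Z')\times\Z_p^\times$ contains the Frobenius of an elliptic curve over $\F_Q$ with trace $A$.
\end{thm}

Taking $m$ prime, we find $\gg Q^{1/4}/\log Q$ missing traces with $|A|\leqslant\sqrt Q$. A similar phenomenon was discovered for Apollonian packings in \cite{HKRS}.

Inside an isogeny class, the fibres of the family are counted by the trace function of a sheaf on the modular curve. The congruence part of this sheaf gives the main term. To bound the remaining part we shift the class by the isogenies of degree dividing a product $M$ of small split primes, and we take a high moment over $X_0(M)$. Shifting and taking moments goes back to Burgess \cite{Bur}, and averaging over a class group action to Linnik (see \cite{EMV}). The gain here is that many shifts live on one curve of small level. Their independence is a non-abelian form of Ihara's lemma. The use of amalgams and of the congruence subgroup property for this purpose is due to Ihara and Serre, and a closely related statement in characteristic zero appears in \cite[Section 4]{CDT}.

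Section \ref{sec:densities} computes the main term and its average over short intervals. Section \ref{sec:Hecke} proves the independence statement (Theorem \ref{thm:independence}), from which Section \ref{sec:cancellation} deduces cancellation in isogeny classes (Theorem \ref{thm:cancellation}). Section \ref{sec:discriminant} contains the reciprocity law, and Section \ref{sec:proofs} assembles the proofs of the results above.

\begin{rem}
Theorem \ref{thm:pointwise} does not locate the exceptional traces. In particular we do not prove Katz's conjecture for any fixed value of $A$.
\end{rem}

\section{Local densities for the trace}\label{sec:densities}

\subsection{The monodromy group}\label{subsec:monodromy}
Until the end of Section \ref{sec:cancellation} we are in setting (I) or (II), with $Q$ large. Then $j$ is separable and $d:=2\deg j$ is bounded. By the Riemann--Hurwitz formula, the number of non-regular values is also bounded. We write $\cM$ for the moduli stack of elliptic curves over $\F_q$, so that $U\to\cM$ has degree $d$.

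Fix a compatible system $\zeta$ of primitive roots of unity of order coprime to $p$. A basis of a Tate module is \emph{normalized} if its Weil pairing is $\zeta$. By Igusa's theorem, the action in a normalized basis maps $\pi_1(\cM)$ onto
\[
G:=\{g\in\GL_2(\widehat\Z'):\ \det g\in q^{\widehat\Z}\}\,,
\]
and the geometric fundamental group is the preimage of $S:=\SL_2(\widehat\Z')$. The group $\Gamma\cap S$ has index at most $d$ in $S$. Since $\SL_2(\widehat\Z)$ is topologically finitely generated, $\Gamma\cap S$ contains the principal congruence subgroup of some bounded level $N$ coprime to $p$.

As $U$ is geometrically connected, the elements of $\Gamma$ with determinant $Q$ form one coset of $\Gamma\cap S$. Let $\varphi$ be $[S:\Gamma\cap S]$ times the characteristic function of this coset. On the matrices of determinant $Q$, the function $\varphi$ depends only on the reduction modulo $N$, is at most $d$, and has mean $1$.

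For an elliptic curve $E$ over $\F_Q$, let $g_E$ be the matrix of its Frobenius in a normalized basis, and let $r^c(E)$ be the number of fixed points of $g_E$ on $G/\Gamma$. Thus
\begin{equation}\label{eq:rc}
r^c(E)=\int_S\varphi(x^{-1}g_Ex)\,dx\,.
\end{equation}

\subsection{Matrices with given trace and determinant}
Let $\ell\neq p$. We equip the set of matrices in $\GL_2(\Z_\ell)$ of determinant $Q$ with its $\SL_2(\Z_\ell)$-invariant probability measure. For $D:=A^2-4Q\neq0$ we call $w_\ell(A)$ the density at $A$ of the trace, with respect to the Haar measure of $\Z_\ell$. Likewise $w_N(A)$ is the density of the trace over $\prod_{\ell\mid N}\Z_\ell$, for the measure weighted by $\varphi$. These functions have mean $1$, and
\[
\nu(A)=w_N(A)\Big/\prod_{\ell\mid N}w_\ell(A)\,.
\]
In other words, $\nu(A)$ is the conditional mean of $\varphi$ given that the trace is $A$. In particular $\nu(A)\leqslant d$.

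The \emph{depth} of a matrix over $\Z_\ell$ is the largest $i$ such that it is scalar modulo $\ell^i$. Let $w_{\ell,i}(A)$ be the contribution to $w_\ell(A)$ of the matrices of depth $i$, and let $\chi_D$ be the Kronecker symbol. The next lemma is essentially in \cite{Gek,AG}.

\begin{lem}\label{lem:local}
Let $\cO_0=\Z_\ell[x]/(x^2-Ax+Q)$.
\begin{enumerate}
\item[(i)] Matrices of trace $A$, determinant $Q$ and depth $i$ exist if and only if some order $\cO_i$ contains $\cO_0$ with index $\ell^i$. They then form one conjugacy class, and
\[
w_{\ell,i}(A)=\big(1-\chi_D(\ell)/\ell\big)^{-1}\cdot[\cO_i^\times:\cO_0^\times]^{-1}\leqslant4\ell^{-i}\,.
\]
In particular $w_\ell(A)=1+O(1/\ell)$.
\item[(ii)] If we weight the measure by a function of the reduction modulo $\ell^a$, the contribution of depth $i$ depends only on $A$ modulo $\ell^{2i+a+1}$.
\end{enumerate}
\end{lem}
\begin{proof}
Write a matrix of depth $i$ as $g=c+\ell^ig_1$, where $c$ is scalar and $g_1$ is not scalar modulo $\ell$. The map $(\tr,\det)$ is smooth at $g_1$. By Hensel's Lemma, for $e>i$ it sends the uniform measure on the ball $g+\ell^e\mathrm{Mat}_2(\Z_\ell)$ to the uniform measure on a coset of a lattice containing $\ell^{e+i}\Z_\ell^2$. Taking $e=i+a+1$ gives (ii).

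The module $\Z_\ell^2$ is free of rank one over $\Z_\ell[g_1]=\cO_i$. This gives the description of the conjugacy classes, and shows that the centralizer of $g$ is $\cO_i^\times$. The measure on a fibre of $(\tr,\det)$ is the restriction of a $\GL_2(\Q_\ell)$-invariant measure on one conjugacy class of $\GL_2(\Q_\ell)$. Hence $w_{\ell,i}(A)$ is inversely proportional to the volume of $\cO_i^\times$.

Modulo $\ell$ there are $\ell^3-\ell$ matrices of determinant $Q$. The non-scalar ones of trace $A$ number $\ell^2+\ell$, $\ell^2-\ell$ or $\ell^2-1$, according as $\chi_D(\ell)$ is $1$, $-1$ or $0$. This gives $w_{\ell,0}(A)$. Finally, $[\cO_i^\times:\cO_0^\times]\geqslant\ell^i/2$.
\end{proof}

\begin{lem}\label{lem:positive}
If $\Gamma$ has an element of trace $A$ and determinant $Q$, then $\nu(A)\gg1$.
\end{lem}
\begin{proof}
Let $g$ be such an element, and let $\ell^a$ exactly divide $N$. If $g$ has depth greater than $a$ at $\ell$, write its component as $c+\ell^ag_1$ and replace $g_1$ by its companion matrix. This preserves the trace, the determinant and the class modulo $N$. So we may suppose that all depths at primes dividing $N$ are bounded. A ball of fixed radius around $g$ then contributes $\gg1$ to $w_N(A)$, as in the previous proof, while the $w_\ell(A)$ are bounded.
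\end{proof}

\subsection{The Frobenius in an isogeny class}

\begin{lem}\label{lem:shift}
Let $A$ be an ordinary trace and let $\ell\neq p$ satisfy $\chi_D(\ell)=1$. Fix a root $\lambda$ of $x^2-Ax+Q$ modulo $\ell$. Dividing $E$ by the $\lambda$-eigenspace of the Frobenius on $E[\ell]$ permutes the curves of trace $A$, and preserves $\#\Aut E$.
\end{lem}
\begin{proof}
The construction is functorial for isomorphisms. The other root gives a quasi-inverse, because $E/E[\ell]\simeq E$.
\end{proof}

\begin{prop}\label{prop:main}
For an ordinary trace $A$ we have
\begin{equation}\label{eq:h}
h(A)=\frac{\sqrt{|D|}}{2\pi}\,L(1,\chi_D)\prod_{\ell\neq p}\frac{w_\ell(A)}{w_{\ell,0}(A)}\ll\sqrt{|D|}\,(\log Q)^2\,.
\end{equation}
If $\sqrt D$ does not lie in the $N$-th cyclotomic field, then
\[
\sum_{a(E)=A}\frac{r^c(E)}{\#\Aut E}=\nu(A)\,h(A)\,.
\]
\end{prop}
\begin{proof}
Let $\cO'$ be the order of discriminant $D$. By Deuring's theory \cite{Wat}, each order $\cO\supseteq\cO'$ is the endomorphism ring of $\#\Pic\cO$ curves of trace $A$. For these curves the Frobenius has depth $v_\ell([\cO:\cO'])$ at $\ell$. The class number formula for orders reads
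\[
\frac{\#\Pic\cO}{\#\cO^\times}=\frac{\sqrt{|D|}}{2\pi}\,L(1,\chi_D)\prod_\ell\,[(\cO\otimes\Z_\ell)^\times:(\cO'\otimes\Z_\ell)^\times]^{-1}\,.
\]
Together with Lemma \ref{lem:local} this gives \eqref{eq:h}; note that only primes dividing $D$ contribute to the product. It also shows that, for $E$ chosen with weight $1/\#\Aut E$, the $\GL_2(\widehat\Z')$-conjugacy class of $g_E$ is distributed like that of a random matrix of trace $A$ and determinant $Q$.

Choose moreover a normalized basis of $E[N]$ at random, and consider the law of the resulting Frobenius matrix. By \eqref{eq:rc} it suffices to show that this law is invariant under conjugation by $\GL_2(\Z/N\Z)$. It is clearly invariant under $\SL_2(\Z/N\Z)$. By the assumption on $D$, each class in $(\Z/N\Z)^\times$ contains a prime $\ell\neq p$ with $\chi_D(\ell)=1$. The permutation in Lemma \ref{lem:shift} preserves Frobenius matrices modulo $N$ and raises the Weil pairing of a basis to the power $\ell$. So the law is also invariant under $\mathrm{diag}(\ell,1)$.
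\end{proof}

\subsection{Averages over short intervals}
We use the following result, which is essentially due to Elliott.

\begin{lem}[{\cite[Lemma 2.3]{CDKS}}]\label{lem:Elliott}
Let $\alpha\geqslant1$ and $x\geqslant3$. There is a set of at most $x^{2/\alpha}$ integers such that every non-principal Dirichlet character $\chi$ of modulus at most $x$, with conductor outside this set, satisfies
\[
L(1,\chi)=\big(1+O_\alpha((\log x)^{-\alpha})\big)\prod_{\ell\leqslant(\log x)^{8\alpha^2}}\big(1-\chi(\ell)/\ell\big)^{-1}\,.
\]
\end{lem}

\begin{defi}\label{def:generic}
Fix $\alpha\geqslant1$ and set $y:=(\log4Q)^{8\alpha^2}$. An ordinary trace $A$ is \emph{$\alpha$-generic} if the following holds: the conductor of $\chi_D$ avoids the sets of Lemma \ref{lem:Elliott} for $(\alpha,4Q)$ and $(2\alpha,4Q)$; the $N$-th cyclotomic field does not contain $\sqrt D$; all curves of trace $A$ have regular $j$-invariant.
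\end{defi}

An imaginary quadratic field has $O(\log Q)$ integers of norm $Q$, and a $j$-invariant belongs to $O(1)$ curves over $\F_Q$. Hence only $O(Q^{2/\alpha}\log Q)$ ordinary traces fail to be $\alpha$-generic.

\begin{lem}\label{lem:split}
If $A$ is $\alpha$-generic, at least $y/2$ primes $\ell\in(y,y^4]$ satisfy $\chi_D(\ell)=1$.
\end{lem}
\begin{proof}
Comparing the two approximations of $L(1,\chi_D)$ gives $\sum_{y<\ell\leqslant y^4}\chi_D(\ell)/\ell=o(1)$. The sum of $1/\ell$ over this range is $\log4+o(1)$, and the primes dividing $D$ contribute $o(1)$ to it. So the primes with $\chi_D(\ell)=1$ contribute $\log2+o(1)>1/2$.
\end{proof}

\begin{prop}\label{prop:average}
Set $\mathfrak S(A):=2\pi\,\nu(A)h(A)/\sqrt{|D|}$ if $A$ is an ordinary trace, and $\mathfrak S(A):=0$ for the other integers. Fix $\delta>0$. Uniformly for the intervals $I\subseteq[-2\sqrt Q,2\sqrt Q]$ of length $|I|\geqslant Q^\delta$ we have
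\[
\sum_{A\in I}\mathfrak S(A)=(1+o(1))\,|I|\,.
\]
\end{prop}
\begin{proof}
Fix $\alpha\geqslant\max(1,4/\delta)$. In setting (I) let $w_p=1$. In setting (II) let $w_p(A)$ be $0$ if $p\mid A$ and $p/(p-1)$ otherwise. Define
\[
P(A):=w_p(A)\,w_N(A)\prod_{\ell\leqslant y,\ \ell\nmid Np}w_\ell(A)\,.
\]
The product of any subset of these factors is $\ll(\log y)^{O(1)}$. At most $O(\log Q)$ primes divide $D$, so \eqref{eq:h} and Lemmas \ref{lem:local} and \ref{lem:Elliott} give $\mathfrak S(A)=(1+O(1/\log Q))P(A)$ for all $\alpha$-generic $A$. The remaining integers contribute $o(|I|)$ to the sums of $\mathfrak S$ and of $P$. It thus suffices to average $P$.

In each factor of $P$ we discard the depths $i$ with $\ell^i>y^2$. By Lemma \ref{lem:local} we obtain
\[
w_pw_N=1+\delta_0+O(y^{-2})\,,\qquad w_\ell=1+\delta_\ell+O(y^{-2})\,,
\]
where $\delta_0\ll1$ and $\delta_\ell\ll1/\ell$ are periodic functions of mean zero, with pairwise coprime periods of size $y^{O(1)}$. Hence $P=(1+\delta_0)\prod_\ell(1+\delta_\ell)+o(1)$.

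We expand this product and set $t=\lfloor\log\log Q\rfloor$. The terms with more than $t$ factors add up to
\[
\ll\sum_{i\geqslant t}\frac{(O(\log\log y))^i}{i!}=o(1)\,.
\]
There are $y^{O(t)}=Q^{o(1)}$ other terms. Apart from the constant $1$, each of them has mean zero, and has size and period at most $Q^{o(1)}$. Their total over $I$ is therefore at most $Q^{o(1)}$ in absolute value.
\end{proof}

\section{Hecke translates of noncongruence sheaves}\label{sec:Hecke}

\subsection{Notation}
Let $M$ be squarefree and coprime to $6p$. We denote by $\cM_0(M)$ the stack of pairs $(E,C)$, where $C$ is a subgroup of order $M$. For a divisor $w$ of $M$, and for a prime $\ell\nmid 6Mp$, we have finite \'etale maps
\[
\begin{array}{ll}
\pi_w:\cM_0(M)\to\cM\,, & (E,C)\mapsto E/C[w]\,,\\
s:\cM_0(M\ell)\to\cM_0(M)\,, & (E,C)\mapsto(E,C[M])\,,\\
t:\cM_0(M\ell)\to\cM_0(M)\,, & (E,C)\mapsto(E/C[\ell],C/C[\ell])\,.
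\end{array}
\]
The Atkin--Lehner involution exchanges $s$ and $t$.

Fix a prime $\lambda\neq p$ and an isomorphism $\overline\Q_\lambda\simeq\C$. In this section a \emph{sheaf on $\cM_0(M)$} is a lisse $\overline\Q_\lambda$-sheaf with finite monodromy on some dense open substack of $\cM_0(M)_{\Fb_p}$. We view it as a representation of the fundamental group of the generic point. Let $\cC$ be the kernel of the action of this group on the prime-to-$p$ Tate module. A sheaf is \emph{congruence} if $\cC$ acts trivially, that is, if it becomes constant at some full level coprime to $p$.

Isogenous curves have the same rational Tate module, so both $s$ and $t$ identify the group $\cC$ for $M\ell$ with the group $\cC$ for $M$. The prime-to-$p$ torsion is unramified on $\cM_0(M)$ and tamely ramified at the cusps. Hence $\cC$ contains the inertia groups at the points of $\cM_0(M)$, and the wild inertia groups at the cusps.

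\subsection{A variant of Ihara's lemma}
We begin in characteristic zero. Write $\tau=\mathrm{diag}(\ell,1)$. If $\beta$ is a representation of $\Gamma_0(M)$, its pullback by $t$ is the representation $\beta'(\gamma)=\beta(\tau\gamma\tau^{-1})$ of $\Gamma_0(M\ell)$.

\begin{lem}\label{lem:Ihara}
Let $\ell\nmid6M$, and let $\alpha,\beta$ be complex representations of $\Gamma_0(M)$ whose images are finite of order coprime to $\ell$. If $\alpha\otimes\beta'$ has a non-zero vector fixed by a congruence subgroup, then so does $\alpha$.
\end{lem}
\begin{proof}
Let $\Gamma(n\ell^a)$ fix a non-zero vector, where $n\geqslant3$ is a multiple of $M$ coprime to $\ell$, and $a\geqslant1$. Set $H=\Gamma(n)\cap\Gamma_0(\ell)$. The group $H$ acts on the fixed vectors through a quotient of $H/\Gamma(n\ell^a)$ of order coprime to $\ell$, hence through the diagonal torus $\F_\ell^\times$ of $\SL_2(\F_\ell)$. So the restriction of $\alpha\otimes\beta'$ to $H$ contains a character $\xi$ of $\F_\ell^\times$.

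\emph{The character $\xi$ is trivial.} Let $\Lambda\subset\C$ be a finite extension of the ring of Witt vectors of $\Fb_\ell$, which we enlarge when necessary. The local systems given by $\alpha$ and $\beta$ on the full level curve $Y(n)_\C$ have monodromy of order coprime to $\ell$. They therefore extend to $Y(n)_\Lambda$, see \cite[XIII, 2.9]{SGA1}. Let $Z$ be the model over $\Lambda$ of the modular curve of $H$ that classifies a level $n$ structure and a subgroup scheme of order $\ell$ \cite{DR}. It is normal and both degeneracy maps extend to it, so $\alpha\otimes\beta'$ extends to $Z$. After enlarging $\Lambda$, the monodromy group on $Z$ is the same as on $Z_\C$. Thus $\xi$ extends to a local system on $Z$.

On the open subscheme $Z^\circ$ where the subgroup is \'etale, the torsor of its generators gives a second extension of $\xi$. After enlarging $\Lambda$ the two extensions agree on the generic fibre, and hence on $Z^\circ$ by normality. The special fibre of $Z^\circ$ is the ordinary locus of one component of the special fibre of $Z$. Over it the torsor is the Igusa curve of level $\ell$, which is totally ramified at the supersingular points \cite[12.6]{KM}. The first extension is unramified at these points, so $\xi=1$.

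\emph{Gluing.} We now know that $\alpha$ and the dual of $\beta'$ have a common constituent on $H$. Note that $H$ is the intersection of $H_1=\Gamma(n)$ and $H_2=\tau^{-1}\Gamma(n)\tau$, and that $\beta'$ extends to $H_2$. The group $\SL_2(\F_\ell)$ is generated by elements of order $\ell$, so $H_1\cap\ker\alpha$ surjects onto it. It follows that $\alpha(H)=\alpha(H_1)$, and similarly $\beta'(H)=\beta'(H_2)$.

Hence there are irreducible constituents $\alpha_1$ of $\alpha|_{H_1}$ and $\alpha_2$ of the dual of $\beta'|_{H_2}$ that agree on $H$ and have the same image. They define a representation with finite image of the amalgam $H_1*_HH_2$. This amalgam is the principal congruence subgroup of level $n$ in $\SL_2(\Z[1/\ell])$, see \cite[II.1.4]{Trees}. By the congruence subgroup property for $\SL_2(\Z[1/\ell])$ \cite{Men,Ser}, the kernel of $\alpha_1$ is a congruence subgroup.
\end{proof}

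\subsection{The case of positive characteristic}

\begin{prop}\label{prop:Ihara}
Let $\ell\nmid6Mp$, and let $\cA,\cB$ be sheaves on $\cM_0(M)$ whose monodromy groups have order coprime to $\ell$. Suppose that $\cA$ is unramified at some supersingular point. If $s^*\cA\otimes t^*\cB$ has a non-zero congruence subsheaf, then so do $\cA$ and $\cB$.
\end{prop}
\begin{proof}
We may suppose that $\cA$ and $\cB$ are irreducible. As in the previous proof, pulling back by $s$ or $t$ does not change their monodromy groups, so $s^*\cA$ and $t^*\cB$ are irreducible. By assumption $s^*\cA$ and the dual of $t^*\cB$ have a common constituent on the normal subgroup $\cC$. By Clifford's theorem they have the same constituents on $\cC$, and therefore
\begin{equation}\label{eq:kernel}
\cC\cap\ker s^*\cA=\cC\cap\ker t^*\cB\,.
\end{equation}
In particular it suffices to show that $\cA$ is congruence.

\emph{There is no ramification on $\cM_0(M)$.} Let $\Sigma_\cA$ and $\Sigma_\cB$ be the finite sets of points where the sheaves ramify. By \eqref{eq:kernel} we have $s^{-1}\Sigma_\cA=t^{-1}\Sigma_\cB$. So $\Sigma_\cA$ is stable under walks of even length in the $\ell$-isogeny graph over $\Fb_p$. From an ordinary point these walks reach infinitely many points, because they reach endomorphism rings of unbounded conductor. From a supersingular point they reach all supersingular points: this follows from strong approximation, since the reduced norm is surjective on the local units of an Eichler order. Our assumption on $\cA$ thus forces $\Sigma_\cA=\emptyset$, and then $\Sigma_\cB=\emptyset$.

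\emph{The ramification at the cusps is tame.} Pull back $\cA$ to the Tate curve over $\Fb_p((z))$, equipped with a subgroup of order $M$. This gives a representation of the wild inertia group. Let $b(\cA)$ be its largest break in the upper numbering of $\Fb_p((z))$, maximized over all choices of the subgroup. Define $b(\cB)$ in the same way. Now add the subgroup of order $\ell$ generated by $z^{1/\ell}$. The quotient by it is the Tate curve with parameter $z^{1/\ell}$, so the breaks of $t^*\cB$ are at most $b(\cB)/\ell$. By \eqref{eq:kernel} we get $b(\cA)\leqslant b(\cB)/\ell$. By symmetry $b(\cB)\leqslant b(\cA)/\ell$, and both numbers are zero.

\emph{Lifting.} We apply Grothendieck's specialization theorem for the tame fundamental group \cite[XIII, 2.10]{SGA1}, equivariantly, on a cover of full level $3$ or $4$ coprime to $p$. It gives a fully faithful tensor functor from lisse sheaves on $\cM_0(M)_{\Fb_p}$ with finite monodromy that are tame at the cusps to representations of $\Gamma_0(M)$. This functor preserves monodromy groups and congruence sheaves, and it commutes with $s^*$ and $t^*$. By Lemma \ref{lem:Ihara} the irreducible representation $\alpha$ attached to $\cA$ is trivial on some $\Gamma(np^a)$, where $M\mid n$ and $p\nmid n$.

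By tameness, the image under $\alpha$ of $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ has order $e$ coprime to $p$. The matrix $T^{en}$ is trivial modulo $n$, and its conjugates generate $\SL_2(\Z/p^a\Z)$. Hence $\alpha$ is trivial on $\Gamma(n)$, and $\cA$ is congruence.
\end{proof}

\subsection{The sheaf attached to the family}\label{subsec:sheaf}
Let $\cM^\circ\subseteq\cM$ be the open substack of curves with regular $j$-invariant. The map $U\to\cM$ is finite \'etale over $\cM^\circ$, and we call $\cF$ the direct image of the constant sheaf. Its monodromy group is contained in the symmetric group $S_d$. The trace of Frobenius on $\cF$ at $E\in\cM^\circ(\F_Q)$ is
\[
r(E)=\#\{(u,\iota):\ u\in U(\F_Q),\ \iota:\mathcal E_u\xrightarrow{\sim}E\}\,.
\]

The image of $\cC$ in $\pi_1(\cM^\circ)$ is the kernel of the map to $G$. So we have a decomposition $\cF=\cF^{c}\oplus\cF^{nc}$ over $\F_q$, where $\cF^c$ consists of the $\cC$-invariants and is the permutation representation on $G/\Gamma$. The sheaf $\cF^{nc}$ has no non-zero congruence subsheaf, and its trace function is $\rho:=r-r^c$. We extend $\rho$ by zero outside $\cM^\circ$. It takes integer values, and $|\rho|\leqslant d$.

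Let $\theta$ be the proportion of supersingular curves over $\Fb_p$, weighted by $1/\#\Aut E$, whose $j$-invariant is not regular. We have $\theta=0$ in setting (II). In setting (I) we have $\theta\ll1/p$, because the total weight is $(p-1)/24$.

\begin{thm}\label{thm:independence}
Suppose that all prime factors of $M$ exceed $d$. Let $w_1,\ldots,w_n$ be divisors of $M$, one of which occurs exactly once, and suppose $n\theta<1$. Then $\bigotimes_i\pi_{w_i}^*\cF^{nc}$ has no non-zero congruence subsheaf.
\end{thm}
\begin{proof}
We argue by induction on the number of prime factors of $M$. If $M=1$ then $n=1$, and the claim holds by construction. Otherwise take a prime $\ell\mid M$. Grouping the $w_i$ according to whether $\ell$ divides them, we write the sheaf as $s^*\cA\otimes t^*\cB$, where
\[
\cA=\bigotimes_{\ell\nmid w_i}\pi_{w_i}^*\cF^{nc}\qquad\text{and}\qquad\cB=\bigotimes_{\ell\mid w_i}\pi_{w_i/\ell}^*\cF^{nc}
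\]
are sheaves on $\cM_0(M/\ell)$. Since $\ell>d$, their monodromy groups have order coprime to $\ell$. Finite \'etale pullbacks preserve weighted proportions, so $\cA$ ramifies at a proportion at most $n\theta<1$ of the supersingular points. By induction, one of $\cA$ and $\cB$ has no non-zero congruence subsheaf. We conclude by Proposition \ref{prop:Ihara}.
\end{proof}

\section{Cancellation in isogeny classes}\label{sec:cancellation}

\subsection{A moment estimate}
Write $\psi(M)=\prod_{\ell\mid M}(\ell+1)$ for the degree of the maps $\pi_w$. For $(E,C)\in\cM_0(M)(\F_Q)$ we set
\[
F(E,C):=\sum_{w\mid M}\rho(E/C[w])\,.
\]

\begin{prop}\label{prop:moment}
Suppose that $M$ is a product of $v$ distinct primes that exceed $\max(d,3)$ and differ from $p$. If $k\geqslant1$ and $2k\theta<1$, then
\[
\sum_{(E,C)}\frac{F(E,C)^{2k}}{\#\Aut(E,C)}\ll k\,d^{2k}\,\psi(M)\,\big(k^{2k}\,2^{vk}\,Q+2^{2vk}\sqrt Q\big)\,,
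\]
with an implied constant independent of $k$ and $M$.
\end{prop}
\begin{proof}
We expand the power as a sum over tuples $(w_1,\ldots,w_{2k})$. At most $k^{2k}2^{vk}$ tuples have no entry occurring exactly once. The weighted number of pairs $(E,C)$ is at most $\psi(M)Q$, so each of these tuples contributes at most $d^{2k}\psi(M)Q$.

For any other tuple, the contribution is the weighted sum of the Frobenius traces of $\cT=\bigotimes_i\pi_{w_i}^*\cF^{nc}$ over $V=\bigcap_i\pi_{w_i}^{-1}\cM^\circ$. This sheaf is pure of weight zero, has rank at most $d^{2k}$, and has no geometric invariants by Theorem \ref{thm:independence}. Thus only $H^1_c(V_{\Fb_p},\cT)$ can be non-zero. By the trace formula \cite{Beh} and Deligne's theorem \cite{Del}, the contribution is at most $\sqrt Q\cdot\dim H^1_c$ in absolute value.

We bound this dimension on the cover of $V$ given by a full level $3$ or $4$ structure. This cover is a curve with $O(1)$ geometric components, each of genus $O(\psi(M))$ and with $O(k\psi(M))$ punctures. The total Swan conductor of $\cF$ at that level is bounded: it is fixed in setting (II), and it is zero in setting (I) because $p>d$. The maps $\pi_w$ are \'etale away from the cusps and tame at the cusps. So the largest breaks of each $\pi_w^*\cF^{nc}$, summed over all points, give $O(\psi(M))$. The largest break of a tensor product is at most the maximum of those of the factors, and hence the total Swan conductor of $\cT$ is $O(kd^{2k}\psi(M))$. The Grothendieck--Ogg--Shafarevich formula gives $\dim H^1_c\ll kd^{2k}\psi(M)$. There are at most $2^{2vk}$ tuples, and the result follows.
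\end{proof}

\subsection{The noncongruence part}
For an ordinary trace $A$ we define
\[
T(A):=\sum_{a(E)=A}\frac{\rho(E)}{\#\Aut E}\,.
\]

\begin{thm}\label{thm:cancellation}
Fix $\eps>0$ and $\alpha\geqslant1$. There is $c>0$ such that, setting $\eta=e^{-c\log Q/\log\log Q}$, the sum of $h(A)$ over the $\alpha$-generic traces with $|T(A)|>\eta\,h(A)$ is at most $Q^{1/2+3\eps+o(1)}$.
\end{thm}
\begin{proof}
With $y$ as in Definition \ref{def:generic}, set
\[
v=\Big\lfloor\frac{\eps\log Q}{4\log y}\Big\rfloor\qquad\text{and}\qquad k=\Big\lceil\frac{\log Q}{v}\Big\rceil\asymp\log\log Q\,.
\]
For large $Q$ we have $2k\theta<1$, $v\leqslant y/2$, $y>\max(d,3)$ and $p\notin(y,y^4]$. By Lemma \ref{lem:split}, for each $\alpha$-generic $A$ we can choose a product $M_A$ of $v$ distinct primes $\ell\in(y,y^4]$ with $\chi_D(\ell)=1$. Then $M_A\leqslant Q^\eps$ and $\psi(M_A)\leqslant2Q^\eps$.

For each $\ell\mid M_A$ choose a root of $x^2-Ax+Q$ modulo $\ell$. If $E$ has trace $A$, let $C_E$ be the sum of the corresponding eigenspaces of the Frobenius. Then $(E,C_E)$ is a point of $\cM_0(M_A)(\F_Q)$ with the same automorphisms as $E$. By Lemma \ref{lem:shift}, for each $w\mid M_A$ the map $E\mapsto E/C_E[w]$ is a weight-preserving permutation of the curves of trace $A$. Hence
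\[
T(A)=2^{-v}\sum_{a(E)=A}\frac{F(E,C_E)}{\#\Aut E}\,,
\]
and H\"older's inequality gives
\[
\frac{T(A)^{2k}}{h(A)^{2k-1}}\leqslant2^{-2vk}\sum_{a(E)=A}\frac{F(E,C_E)^{2k}}{\#\Aut(E,C_E)}\,.
\]

We sum over all $A$ with a given value $M_A=M$. The points $(E,C_E)$ that occur are distinct, so Proposition \ref{prop:moment} bounds the sum by
\[
\ll k\,d^{2k}\,Q^\eps\,\big(k^{2k}2^{-vk}Q+\sqrt Q\big)\leqslant Q^{1/2+\eps+o(1)}\,.
\]
Here we have used $(dk)^{2k}=Q^{o(1)}$ and $2^{vk}\geqslant\sqrt Q$. Summing over $M\leqslant Q^\eps$ we find
\[
\sum_{A\ \alpha\text{-generic}}h(A)\,\Big(\frac{T(A)}{h(A)}\Big)^{2k}\leqslant Q^{1/2+2\eps+o(1)}\,.
\]
Since $k\ll\log\log Q$, we have $\eta^{-2k}\leqslant Q^\eps$ if $c$ is small enough. The statement follows.
\end{proof}

\section{The eighth root of the discriminant}\label{sec:discriminant}

In this section $p$ is odd and $Q$ is an even power of $p$, so that $Q\equiv1\pmod8$. Let $E$ be an elliptic curve over $\F_Q$ with $a(E)\equiv1\pmod p$. The norm of the Hasse invariant to $\F_p$ is $a(E)$ modulo $p$. Hence there is a differential $\omega$ over $\F_Q$ with $\Ha(E,\omega)=1$, unique up to $\F_p^\times$. We define
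\[
\sigma(E):=\Delta(E,\omega)^{(Q-1)/8}\,.
\]
This does not depend on $\omega$, because $\Delta$ has weight $12$ and the elements of $\F_p^\times$ are squares in $\F_Q$. The next lemma may be compared with the computation of genus characters on isogeny classes in \cite{CSV}.

\begin{lem}\label{lem:reciprocity}
Let $\phi:E\to E'$ be an isogeny over $\F_Q$ of prime degree $\ell\nmid2p$, and let the Frobenius act on its kernel as multiplication by $\lambda$. Then
\[
\sigma(E')=\Big(\frac\lambda\ell\Big)\,\sigma(E)^\ell\,.
\]
\end{lem}
\begin{proof}
Define $\omega'$ by $\phi^*\omega'=\omega$. Since $\phi$ is \'etale, we have $\Ha(E',\omega')=1$. Let $x$ be a Weierstrass coordinate for $(E,\omega)$, and consider the odd function $\Psi=dx/\omega$. We use the classical identity (compare \cite{DD})
\begin{equation}\label{eq:Delta}
\Delta(E,\omega)^\ell=\Delta(E',\omega')\prod_{0\neq P\in\ker\phi}\Psi(P)^4\,.
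\end{equation}
To verify it, note that the ratio of the two sides has weight zero and is a unit on $Y_0(\ell)$. On the Tate curve with parameter $z$, differential $du/u$ and kernel $\mu_\ell$, we have $\Psi\equiv u(1+u)/(1-u)^3\pmod z$. So the product is $\ell^{-12}$ modulo $z$, while $\Delta(E',\omega')=\ell^{12}z^\ell+\cdots$. The ratio thus takes the value $1$ at this cusp. As $X_0(\ell)$ has only one other cusp, the ratio is constant.

Let $P$ generate $\ker\phi$ and set $Y=\prod_{i=1}^{(\ell-1)/2}\Psi(iP)$. The product in \eqref{eq:Delta} is $Y^8$, and Gauss's lemma gives $Y^Q=\big(\frac\lambda\ell\big)Y$. We conclude by raising \eqref{eq:Delta} to the power $(Q-1)/8$.
\end{proof}

\begin{prop}\label{prop:sign}
With $R$, $Q$, $m$ and $A$ as in Theorem \ref{thm:obstruction}, every elliptic curve over $\F_Q$ of trace $A$ satisfies $\sigma(E)=-1$.
\end{prop}
\begin{proof}
By Deuring's theorem there is a curve $E_0$ over $\F_R$ of trace $m$, and over $\F_Q$ it has trace $A$. Since $m\equiv1\pmod p$, we can choose $\omega$ over $\F_R$ with $\Ha(E_0,\omega)=1$. Write $\Delta_0=\Delta(E_0,\omega)$.

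Let $E_1$ be the quadratic twist of $E_0$ over $\F_R$. We have $m\equiv R\equiv1\pmod4$, so the Frobenius satisfies $x^2+x+1=0$ on $E_1[4]$ and has order $3$ there. The $4$-division field of a curve $y^2=\prod(x-e_i)$ contains the square roots of all $e_i-e_j$, and hence a fourth root of the discriminant. So the discriminant of $E_1$ is a fourth power in $\F_R$. Twisting multiplies it by the sixth power of a non-square, whence $\Delta_0^{(R-1)/4}=-1$. As $(R+1)/2$ is odd, we get $\sigma(E_0)=-1$ over $\F_Q$.

The discriminant $A^2-4Q$ is coprime to $2p$. By Tate's theorem, any curve $E$ of trace $A$ is thus linked to $E_0$ by an isogeny over $\F_Q$ of degree coprime to $2p$. This isogeny is a composition of multiplication maps and of isogenies of prime degree $\ell\nmid2p$. By Lemma \ref{lem:reciprocity} it suffices to show that every root $\lambda\in\F_\ell$ of $x^2-Ax+Q$ is a square. We have
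\[
(\lambda+R)^2=\lambda\,(A+2R)=\lambda\,m^2\,,
\]
which settles the case $\ell\nmid m$. If $\ell\mid m$ then $\lambda=-R$, which is a square because $R$ is a square and $\ell\equiv1\pmod4$.
\end{proof}

\begin{exa}
For $p=3$ the curves with Hasse invariant $1$ are $y^2=x^3+x^2-\Delta$. So the family of Theorem \ref{thm:obstruction} is
\[
y^2=x^3+x^2-t^8\,.
\]
Taking $m=1$ and $m=13$, we see that no fibre has trace $-17$ over $\F_{3^4}$, and no fibre has trace $7$ over $\F_{3^8}$.
\end{exa}

\section{Proofs of the statements in the Introduction}\label{sec:proofs}

\subsection{Individual traces}

\begin{proof}[Proof of Theorem \ref{thm:pointwise}]
We may suppose $\eps<1$, and we take $\alpha=4/\eps$. If $A$ is $\alpha$-generic, Section \ref{subsec:sheaf} and Proposition \ref{prop:main} give
\[
\cN(A)=\sum_{a(E)=A}\frac{r(E)}{\#\Aut E}=\nu(A)\,h(A)+T(A)\,.
\]
Apply Theorem \ref{thm:cancellation} with $\eps/4$ in place of $\eps$. Let $X$ consist of the traces with $|T(A)|>\eta\,h(A)$ and of those that are not $\alpha$-generic. There are $O(Q^{\eps/2}\log Q)$ traces of the second kind, and by \eqref{eq:h} they contribute $O(Q^{1/2+\eps})$ to $\sum h(A)$.
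\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:localglobal}]
For $|A|\leqslant\sqrt Q$ we have $h(A)=Q^{1/2+o(1)}$, by \eqref{eq:h} and Siegel's theorem. So the set $X$ given by Theorem \ref{thm:pointwise} for $\eps/2$ has $O(Q^\eps)$ elements in this range. For the other traces under consideration we have $1\ll\nu(A)\leqslant d$ by Lemma \ref{lem:positive}.
\end{proof}

\subsection{Short intervals}

\begin{proof}[Proof of Theorem \ref{thm:ST}]
Note that $Q\mu(J)\geqslant Q^{1/2+\eps}$ and $|J|\geqslant Q^\eps$. The supersingular fibres are negligible. Indeed, their number is bounded in setting (II), and in setting (I) it is $O(\sqrt p\log p)$ by the class number formula for the supersingular $j$-invariants in $\F_p$.

Apply Theorem \ref{thm:pointwise} with $\eps/2$. Each curve over $\F_Q$ has at most $d$ preimages $(u,\iota)$, so $\cN(A)\leqslant d\,h(A)$, and also $\nu(A)\leqslant d$. Hence the traces in $X$ contribute $O(Q^{1/2+\eps/2})$ both to $\sum\cN(A)$ and to $\sum\nu(A)h(A)$. By \eqref{eq:h} we have $\sum_{A\in J}h(A)\ll(\log Q)^2\,Q\mu(J)$, so the error terms for the other traces add up to $o(Q\mu(J))$. The number of fibres with trace in $J$ is therefore
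\[
\frac1{2\pi}\sum_{A\in J}\sqrt{4Q-A^2}\ \mathfrak S(A)+o(Q\mu(J))\,.
\]
Divide $J$ into intervals of length between $Q^{\eps/2}$ and $2Q^{\eps/2}$. On each of them we bound $\sqrt{4Q-A^2}$ by its minimum and its maximum, and we apply Proposition \ref{prop:average}. The function $\sqrt{4Q-x^2}$ has total variation $O(\sqrt Q)$, so the first term above is $(1+o(1))\,Q\mu(J)+O(Q^{1/2+\eps/2})$.
\end{proof}

\subsection{The missing traces}

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
The pairs $(E,\omega)$ with $\Ha(E,\omega)=1$ are classified by the Igusa curve of level $p$, which is smooth and geometrically connected \cite[Chapter 12]{KM}. The unit $\Delta$ has valuation $1$ on the Tate curve, so $U$ is also smooth and geometrically connected. A fibre of trace $A$ over a point of $U(\F_Q)$ would satisfy $\sigma(E)=t^{Q-1}=1$. By Proposition \ref{prop:sign} there is no such fibre.

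Let $U'$ be the curve obtained by extracting only a fourth root of $\Delta$. A curve of trace $A$ satisfies $\sigma(E)^2=1$, so it is the fibre at some point of $U'(\F_Q)$. It remains to show that $\pi_1(U)$ and $\pi_1(U')$ have the same image in $\GL_2(\widehat\Z')\times\Z_p^\times$. Since $U\to U'$ has degree $2$, it suffices to show that $t$ does not lie in the field $L$ that this representation cuts out over $\Fb_p(U')$.

The fourth roots of $\Delta$ lie in the $4$-division field. So $L$ is the compositum of the function fields of the curves of full level coprime to $p$ and of the Igusa curves of level $p^a$. Take a place of $L$ above a supersingular point, and let $\omega_0$ be a differential with good reduction there. Normalize the valuation so that $\Ha(E,\omega_0)$ has valuation $1$. At the levels coprime to $p$ the value group is $\Z$, because the Hasse invariant has simple zeros \cite[12.4]{KM}. The Igusa tower has Galois group $\Z_p^\times$, so the value group of $L$ is contained in $\frac1{p-1}\Z[1/p]$.

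The condition $\Ha(E,\omega)=1$ shows that $\omega/\omega_0$ has valuation $1/(p-1)$. Thus $\Delta(E,\omega)$ has valuation $-12/(p-1)$, and $t$ would have valuation $-3/(2(p-1))$. As $p$ is odd, this number does not belong to the value group.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} J.~D. Achter and J.~Gordon, \emph{Elliptic curves, random matrices and orbital integrals}, with an appendix by S.~A. Altu\u g, Pacific J. Math. 286 (2017), 1--24.

\bibitem{BZ} S.~Baier and L.~Zhao, \emph{The Sato--Tate conjecture on average for small angles}, Trans. Amer. Math. Soc. 361 (2009), 1811--1832.

\bibitem{Beh} K.~Behrend, \emph{The Lefschetz trace formula for algebraic stacks}, Invent. Math. 112 (1993), 127--149.

\bibitem{Bur} D.~A. Burgess, \emph{The distribution of quadratic residues and non-residues}, Mathematika 4 (1957), 106--112.

\bibitem{CDT} F.~Calegari, V.~Dimitrov and Y.~Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. 38 (2025), 627--702.

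\bibitem{CSV} W.~Castryck, J.~Sot\'akov\'a and F.~Vercauteren, \emph{Breaking the decisional Diffie--Hellman problem for class group actions using genus theory}, in Advances in Cryptology, CRYPTO 2020, Springer, 2020.

\bibitem{CDKS} V.~Chandee, C.~David, D.~Koukoulopoulos and E.~Smith, \emph{The frequency of elliptic curve groups over prime finite fields}, Canad. J. Math. 68 (2016), 721--761.

\bibitem{DKS} C.~David, D.~Koukoulopoulos and E.~Smith, \emph{Sums of Euler products and statistics of elliptic curves}, Math. Ann. 368 (2017), 685--752.

\bibitem{Del} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem{DR} P.~Deligne and M.~Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, in Modular functions of one variable II, Lecture Notes in Math. 349, Springer, 1973, 143--316.

\bibitem{DD} T.~Dokchitser and V.~Dokchitser, \emph{Local invariants of isogenous elliptic curves}, Trans. Amer. Math. Soc. 367 (2015), 4339--4358.

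\bibitem{EMV} J.~S. Ellenberg, P.~Michel and A.~Venkatesh, \emph{Linnik's ergodic method and the distribution of integer points on spheres}, in Automorphic representations and $L$-functions, Tata Inst. Fund. Res., 2013, 119--185.

\bibitem{Gek} E.-U. Gekeler, \emph{Frobenius distributions of elliptic curves over finite prime fields}, Int. Math. Res. Not. 2003, no.~37, 1999--2018.

\bibitem{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{HKRS} S.~Haag, C.~Kertzer, J.~Rickards and K.~E. Stange, \emph{The local-global conjecture for Apollonian circle packings is false}, Ann. of Math. 200 (2024), 749--770.

\bibitem{HW} M.~H. Hamdar and T.~Wang, \emph{Joint Sato--Tate laws for transformations of Hecke eigenvalues: the vertical case}, arXiv:2604.24753.

\bibitem{Katz} N.~M. Katz, \emph{Lang--Trotter revisited}, Bull. Amer. Math. Soc. 46 (2009), 413--457.

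\bibitem{KM} N.~M. Katz and B.~Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Stud. 108, Princeton University Press, 1985.

\bibitem{Ma} Z.~Y. Ma, \emph{Refinements on vertical Sato--Tate}, arXiv:2310.08791.

\bibitem{Men} J.~Mennicke, \emph{On Ihara's modular group}, Invent. Math. 4 (1967), 202--228.

\bibitem{Mic} P.~Michel, \emph{Rang moyen de familles de courbes elliptiques et lois de Sato--Tate}, Monatsh. Math. 120 (1995), 127--136.

\bibitem{MM} S.~J. Miller and M.~R. Murty, \emph{Effective equidistribution and the Sato--Tate law for families of elliptic curves}, J. Number Theory 131 (2011), 25--44.

\bibitem{Ser} J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. 92 (1970), 489--527.

\bibitem{Trees} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{Wat} W.~C. Waterhouse, \emph{Abelian varieties over finite fields}, Ann. Sci. \'Ecole Norm. Sup. (4) 2 (1969), 521--560.

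\end{thebibliography}

\end{document}
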